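\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\bs}{\backslash}
\newcommand{\ve}{\varepsilon}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
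\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Rational points on subvarieties of expanding horospheres]{Effective equidistribution of rational points on subvarieties of expanding horospheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the primitive rational points of denominator $q$ on an expanding closed horosphere in the space of lattices still equidistribute when they are required to lie, modulo $q$, on an arbitrary nondegenerate algebraic variety, such as a curve. This holds with a power saving for every squarefree $q$ without large prime factors. For horospheres parametrized by vectors, equidistribution holds for almost all $q$. Both results come from a theorem of sum-product type for Hecke correspondences in any rank: every product subset of a Hecke orbit of friable level equidistributes, provided that its local factors are not concentrated on hyperplanes. Such a subset may have only $q^{\ve}$ elements. The proof combines non-divergence estimates, growth in $\SL_d(\Z/r\Z)$ and the spectral gap for Hecke operators. We apply the result to small solutions of linear congruences whose coefficients lie on a curve. We also obtain equidistribution of very small orbits of CM points of friable conductor.
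\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setup}
Fix integers $1\le n\le m$, and put $d=m+n$, $G=\SL_d(\R)$ and $\Gamma=\SL_d(\Z)$. Vectors are rows. We identify $X=\Gamma\bs G$ with the space of unimodular lattices in $\R^d$ through $\Gamma g\mapsto\Z^dg$, and write $\mu$ for its invariant probability measure. For any lattice $L\subset\R^d$, let $[L]\in X$ be its rescaling to covolume one.

For $T\in\M_{m\times n}(\R)$ and $y>0$ put
\[
n_+(T)=\begin{pmatrix}I_m&T\\0&I_n\end{pmatrix},\qquad
D(y)=\begin{pmatrix}y^{-n/m}I_m&0\\0&yI_n\end{pmatrix}.
\]
As $T$ varies, $\Gamma n_+(T)D(y)$ traces out a closed horosphere, which expands with $y$. Its rational points of denominator $q$ are
\[
x_{q,y}(R)=\Gamma\, n_+(q^{-1}R)D(y),\qquad R\in\M_{m\times n}(\Z/q\Z).
\]
The matrix $R$ is \emph{primitive} if its rows generate $(\Z/q\Z)^n$.

At the height $y=q$ the primitive points lie on a proper homogeneous submanifold of $X$. Einsiedler, Mozes, Shah and Shapira \cite{EMSS} proved that they equidistribute there, jointly with $q^{-1}R$, and El-Baz, Lee and Str\"ombergsson \cite{ELS} proved this with a power saving. At intermediate heights the points can spread over all of $X$. The central height $y=q^{m/d}$ is of particular interest, because there $x_{q,y}(R)$ is the rescaled lattice of solutions $(\xi,z)\in\Z^m\times\Z^n$ of the congruence $\xi R\equiv z\bmod q$.

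We study what happens when $R$ has to satisfy polynomial equations modulo $q$. Let $V$ be a closed subscheme of $\M_{m\times n}$ over $\Z$ with geometrically integral generic fibre. We call $V$ \emph{nondegenerate} if the minors of $R$ of all sizes, together with the constant $1$, are linearly independent functions on $V(\C)$. For $n=1$ this just means that $V$ lies in no affine hyperplane. Let $\cR_q(V)$ be the set of primitive matrices in $V(\Z/q\Z)$. We only consider those $q$ for which it is nonempty.

\subsection{Informal statement of the main result}
For a function $f$ on $(\R/\Z)^{mn}\times X$, put
\[
\mathcal A_{q,y}(f)=\frac1{\#\cR_q(V)}\sum_{R\in\cR_q(V)}f\bigl(q^{-1}R,\,x_{q,y}(R)\bigr).
\]
We prove that $\mathcal A_{q,y}(f)$ converges to the integral of $f$ for every nondegenerate $V$, whenever $q^\ve\le y\le q^{1-\ve}$ and $q$ factors well enough. If $n=1$, almost every integer factors well enough.

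There is no condition on the dimension of $V$, and $V$ need not have any symmetry. For example, it may be the curve $b^2=a^3+a+1$ in the plane, or a curve in a space of arbitrarily large dimension. In that case we average over only $q^{1+o(1)}$ of the $q^{mn}$ rational points.

\subsection{Formal statement of the main result}
Fix a left invariant Riemannian metric on $G$, and let $S(f)$ be the sum of the supremum norm and the Lipschitz constant of $f$. An integer is \emph{$P$-friable} if none of its prime factors exceeds $P$.

\begin{theorem}\label{thm:friable}
For every $0<\ve\le\frac12$ there is $\delta=\delta(d,\ve)>0$ with the following property. Let $V$ be nondegenerate, let $q$ be squarefree and $q^\delta$-friable, and let $q^\ve\le y\le q^{1-\ve}$. Then for every bounded Lipschitz function $f$,
\begin{equation}\label{eq:main}
\mathcal A_{q,y}(f)=\int_{(\R/\Z)^{mn}}\int_Xf(T,x)\,d\mu(x)\,dT+O_{V,\ve}\bigl(S(f)\,q^{-\delta}\bigr).
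\end{equation}
\end{theorem}

\begin{theorem}\label{thm:almostall}
Let $n=1$. For every $0<\ve\le\frac12$ there are $\delta>0$ and a set $\cQ\subset\Z^+$ of lower density at least $1-\ve$, both depending only on $d$ and $\ve$, such that \eqref{eq:main} holds for all nondegenerate $V$, all $q\in\cQ$ and all $q^\ve\le y\le q^{1-\ve}$.
\end{theorem}

These are consequences of our main theorem, in which no algebraic structure is assumed. For a prime $p$, let $\Gr_p$ be the set of $m$-dimensional subspaces of $\F_p^d$. A \emph{hyperplane section} of $\Gr_p$ is the zero set of a nonzero linear form in the Pl\"ucker coordinates. For squarefree $q$ put $\Gr_q=\prod_{p\mid q}\Gr_p$, and for $v=(v_p)\in\Gr_q$ put
\[
\Lambda_v=\{\xi\in\Z^d:\ \xi\bmod p\in v_p\text{ for all }p\mid q\}.
\]
This lattice has index $q^n$ in $\Z^d$, and the points $[\Lambda_vg]$ form a Hecke orbit of $\Gamma g$.

Fix $0<\kappa\le\frac12$ and $K\ge1$. We call a probability measure $\nu$ on $\Gr_q$ \emph{diffuse} if it is a product $\bigotimes_{p\mid q}\nu_p$ and each $\nu_p$ gives mass at most $Kp^{-\kappa}$ to every hyperplane section. A \emph{weight} is a function $w(v)=\prod_{p\mid q}w_p(v_p)$ with $|w_p|\le1$. For $g\in G$ put $\hgt(g)=\max(\|g\|,\|g^{-1}\|)$, where $\|\cdot\|$ is the operator norm.

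\begin{theorem}\label{thm:hecke}
There is $\delta=\delta(d,\kappa)>0$ with the following property. Let $q$ be squarefree and $q^\delta$-friable, let $\nu$ be a diffuse measure and $w$ a weight on $\Gr_q$, and let $g_0\in G$ satisfy $\hgt(g_0)\le q^\delta$. Then for every bounded Lipschitz function $f$ on $X$,
\[
\int w(v)f\bigl([\Lambda_vg_0]\bigr)\,d\nu(v)=\int w\,d\nu\int_Xf\,d\mu+O_{d,\kappa,K}\bigl(S(f)\,q^{-\delta}\bigr).
\]
\end{theorem}

When $d=2$ the hyperplane sections are points. The theorem then applies to the product of \emph{arbitrary} sets of at least $p^\kappa$ Hecke neighbours at each prime $p\mid q$.

\begin{remark}
Some condition on the factorization of $q$ is needed in Theorem \ref{thm:hecke}. For prime $q$, one could take $\nu$ uniform on those Hecke points which fall in a fixed open set. For varieties we expect \eqref{eq:main} to hold for prime $q$ too, but our method says nothing about that case. We also do not treat the endpoint $y=q$, and we have not computed $\delta$, which is very small.

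For $n=1$ nondegeneracy cannot be dropped. If $V$ satisfies an integral linear equation, then all the solution lattices contain one fixed nonzero vector, and the points at the central height escape to the cusp. For $n\ge2$ we do not claim that our condition is necessary.
\end{remark}

\subsection{Discussion of the result and layout of the proof}
For the full set of primitive points, the effective results of \cite{LM,EHL,ELS} rest on the equidistribution of complete Hecke orbits \cite{COU} and on bounds for Kloosterman sums. Subsets have been studied mainly for $d=2$. Einsiedler, Luethi and Shah \cite{ELuS} treat the values of a monomial. Fouvry, Kowalski and Michel \cite{FKM} treat Hecke orbits of prime level weighted by trace functions. These subsets are dense, or nearly so, in the Hecke orbit. Much sparser sets can be reached by ergodic methods when they are orbits of a group, as in \cite{EMV} or \cite{BM}. A general curve is not such an orbit, and we know of no earlier equidistribution result for it at the central height, even on average over $q$.

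Theorems \ref{thm:friable} and \ref{thm:almostall} are counterparts modulo $q$ of the theorems of Shah \cite{Shah} and Yang \cite{Yang} on expanding translates of real analytic curves. The closest relative of Theorem \ref{thm:hecke} is the work of Kowalski and Soundararajan \cite{KS}, which builds on Hooley \cite{Hoo}. They show that sets formed by the Chinese Remainder Theorem, whose local factors are not concentrated on hyperplanes, equidistribute in a \emph{torus} for most moduli. Their local factors may be of bounded size, while ours must have size a power of $p$. In return we treat the space of lattices, with a power saving for each individual modulus. There is also an analogy with the work of B\'enard and He \cite{BH} on random walks. There many steps are taken at one place, whereas here only one step is taken at each prime.

The idea of the proof is as follows. If we pass to sublattices for factors $s_1,\dots,s_k$ of $q$ in turn, the basis matrix is multiplied on the left by integer matrices $M_1,\dots,M_k$. When the $s_j$ decrease quickly, a cheap conditioning makes these matrices independent. Each $M_j$ is spread over a set which lies in no coset of a proper algebraic subgroup. Since $M_j$ has small entries, it can be concentrated on a coset of a proper subgroup modulo only a few of the other factors $r$ of $q$. This is in the spirit of Gallagher's larger sieve \cite{Gal}. For a suitable $r$, the method of Bourgain and Gamburd \cite{BG} then shows that $M_k\cdots M_1$ is nearly uniform modulo $r^2$. Hence the sparse set of neighbours at $r$ is seen in a nearly random frame, and a second moment computation applies to it.

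Sections \ref{sec:grass} and \ref{sec:gon} contain the non-divergence estimates, which use a height function in the style of Eskin and Margulis \cite{EM} and Benoist and Quint \cite{BQ}. Section \ref{sec:escape} proves the escape from subgroups. Section \ref{sec:conv} treats convolutions modulo $r^2$. It relies on the flattening theorem of Salehi Golsefidy and Varj\'u \cite{SGV}, and so on \cite{Hel,BGT,PS,Var}, and it adapts an argument of Bourgain and Varj\'u \cite{BV}. The second moment is computed in Section \ref{sec:hecke}, and the three theorems are proved in Section \ref{sec:proof}.

\subsection{Consequences of the main theorem}
Str\"ombergsson and Venkatesh \cite{SV} found the limit distribution of the number of small solutions of a random linear congruence. In \cite{ELS} the coefficients were confined to a macroscopic region. In Section \ref{ss:small} we show that, for almost all moduli, the same law holds when the coefficients are confined to any nondegenerate variety.

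Michel and Venkatesh \cite[Conjecture 1]{MV} conjectured that orbits of CM points under subgroups of the class group equidistribute as soon as their size is a fixed power of the discriminant $\Delta$. Subconvexity gives this for exponents slightly below $\frac12$ (see \cite{HY}), and the Lindel\"of hypothesis would give it for exponents above $\frac14$. In Section \ref{ss:cm} we reach orbits of size $|\Delta|^\ve$, in the case of a fixed field, a friable conductor and a product subgroup which is large at every prime.

\medskip
\noindent\emph{Conventions.} Exponents such as $c,C,\eta,\delta$ depend only on $d$, $\kappa$ and any parameters that are indicated. Implied constants, and the meaning of ``large'', may also depend on $K$. The constant in an $O(\cdot)$ occurring in an exponent depends only on $d$. We often use the bound $C^{\omega(s)}\ll_{C,\ve}s^\ve$, where $\omega(s)$ is the number of prime factors of $s$.

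\section{Diffuse measures on Grassmannians}\label{sec:grass}

The class of diffuse measures on $\Gr_s$ is invariant under $\GL_d(\Z/s\Z)$. Every point of $\Gr_p$ lies on a hyperplane section, so a diffuse measure on $\Gr_s$ satisfies
\begin{equation}\label{eq:atom}
\nu(\{v\})\ll s^{-\kappa/2}.
\end{equation}

Let $v$ be an $m$-dimensional subspace of $\F^d$, where $\F$ is a field. Put
\[
\fp_v=\{Y\in\fsl_d(\F):vY\subset v\},\qquad
\fu_v=\{Y\in\fsl_d(\F):vY=0,\ \F^dY\subset v\},
\]
and for a subspace $F\subset\fsl_d(\F)$ put
\[
e_v(F)=\dim F-\dim(F\cap\fp_v)-\dim(F\cap\fu_v).
\]

\begin{lemma}\label{lem:generic}
There is $0<\kappa_1\le\kappa$ such that the following hold for every diffuse $\nu_p$.
\begin{enumerate}
\item[(a)] For every subspace $F\subset\F_p^d$, we have $\dim F/(F\cap v)=\min(\dim F,n)$ outside a set of $v$ of mass at most $Kp^{-\kappa}$.
\item[(b)] For every subspace $0\ne F\subsetneq\fsl_d(\F_p)$, we have $e_v(F)\ge1$ outside a set of $v$ of mass $O(p^{-\kappa_1})$.
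\end{enumerate}
\end{lemma}

\begin{proof}
For (a), choose an $n$-dimensional subspace $F'$ which contains $F$ or is contained in it. The equality holds when $v\cap F'=0$, and this fails exactly on a hyperplane section.

For (b), put $N=\binom dn$ and $J=N^2+1$. Say that $v_1,\dots,v_J$ are in general position if any $N$ of their Pl\"ucker vectors $\omega_i$ are linearly independent. We claim that over $\C$,
\begin{equation}\label{eq:genpos}
\text{general position implies }\max_ie_{v_i}(F)\ge1\text{ for all }0\ne F\subsetneq\fsl_d.
\end{equation}

We first choose a good Hermitian metric, following Kempf and Ness \cite{KN}. For $g\in\SL_d(\C)$ let $T$ be the norm of $g$ on $\bigwedge^m\C^d$. By general position, $\|\omega_ig\|\gg T$ for all but at most $N-1$ indices. The remaining ones satisfy $\|\omega_ig\|\gg T^{1-N}$, since $\bigwedge^mg$ has determinant one. So $\sum_i\log\|\omega_ig\|\ge(N+1)\log T-O(1)$, and this function attains a minimum. After a change of coordinates the minimum is at $g=I_d$. Let $P_i$ be the orthogonal projection onto $v_i$ and put $Z_i=P_i-\frac mdI_d$. Differentiating in the traceless Hermitian directions gives $\sum_iZ_i=0$.

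Write $\Pi_E$ for the orthogonal projection onto a subspace $E\subset\fsl_d(\C)$. A block computation gives $\ad Z_i=1-\Pi_{\fp_{v_i}}-\Pi_{\fu_{v_i}}$. We always have $\tr(\Pi_F\Pi_E)\ge\dim(F\cap E)$, and equality forces $\Pi_EF\subset F$. Hence
\[
e_{v_i}(F)\ge\tr(\Pi_F\ad Z_i),
\]
and the right-hand sides sum to zero. Suppose that $e_{v_i}(F)\le0$ for all $i$. Then equality holds throughout, so $F$ is invariant under the complex Lie algebra $\fh$ generated by the $Z_i$. As $\fsl_d(\C)$ is simple, \eqref{eq:genpos} will follow once we show that $\fh=\fsl_d(\C)$.

The algebra $\fh$ is closed under adjoints. So if $W\subset\bigwedge^m\C^d$ is $\fh$-invariant, then so is $W^\perp$. Each $\omega_i$ spans the top eigenspace of $Z_i$, and therefore lies in $W$ or in $W^\perp$. One of the two contains $N$ of the $\omega_i$ and is the whole space. Thus $\fh$ acts irreducibly on $\bigwedge^m\C^d$.

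Now write $\fh=\fh_{-1}\oplus\fh_0\oplus\fh_1$ according to the eigenvalues of $\ad Z_1$. The first two summands lie in $\fp_{v_1}$ and preserve $\C\omega_1$. By the Poincar\'e--Birkhoff--Witt theorem, $\omega_1$ generates $\bigwedge^m\C^d$ under $\fh_1$. In particular the second eigenspace of $Z_1$, which has dimension $mn$, equals $\omega_1\fh_1$. So $\fh$ contains a whole off-diagonal block and its adjoint. These generate $\fsl_d(\C)$, which proves \eqref{eq:genpos}.

Statement \eqref{eq:genpos} is a first-order sentence about the field. It therefore holds over $\overline{\F}_p$ for all $p$ large in terms of $d$. Independent samples $v_1,\dots,v_J$ from $\nu_p$ fail to be in general position with probability $O(p^{-\kappa})$. Hence $\nu_p\{v:e_v(F)\le0\}^J\ll p^{-\kappa}$, and (b) holds with $\kappa_1=\kappa/J$. Bounded $p$ are absorbed in the implied constant.
\end{proof}

\section{Geometry of numbers}\label{sec:gon}

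For a lattice $L\subset\R^d$, let $\hgt(L)$ be the least value of $\hgt(g)$ with $\Gamma g=[L]$. Write $\lambda_1$ for the length of a shortest nonzero vector. Reduction theory gives
\begin{equation}\label{eq:reduction}
\hgt(L)\ll\lambda_1([L])^{-d}.
\end{equation}

\begin{lemma}\label{lem:nondiv}
Let $s=p_1\cdots p_J$ be squarefree and $P$-friable. Let $L_0,\dots,L_J$ be random lattices in a Euclidean space of dimension $1\le N\le d^2$, with $L_0$ deterministic and $p_jL_{j-1}\subset L_j\subset p_j^{-1}L_{j-1}$. For a rational subspace $F$, let $|F|_j$ be the covolume of $F\cap L_j$ in $F$. Let $\beta:\{0,\dots,N\}\to[0,N]$ be concave with $\beta(0)=0$, and let $\rho>0$. Suppose that for every $F$:
\begin{enumerate}
\item[(i)] $|F|_0\,s^{\beta(\dim F)}\ge\rho^{\dim F}$;
\item[(ii)] given $L_0,\dots,L_{j-1}$, the probability that $|F|_j<p_j^{\beta(\dim F)}|F|_{j-1}$ is $O(p_j^{-\kappa_1})$.
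\end{enumerate}
Then for every $\ve>0$ we have $\lambda_1(L_J)\ge\rho P^{-2N^2}s^{-\ve}$ with probability $1-O_\ve(s^{-\ve\kappa_1/(4N)})$.
\end{lemma}

\begin{proof}
For $F$ of dimension $k$ put
\[
u_j(F)=\log|F|_j+\beta(k)\log(p_{j+1}\cdots p_J)-k\log\rho+2Nk(N-k)\log P,
\]
and let $U_j=\min_Fu_j(F)$. By (i), $U_0\ge0$. We always have $u_j(F)\ge u_{j-1}(F)-2N\log p_j$.

Suppose that neither of $F,F'$ contains the other. The inequality $|F|_j|F'|_j\ge|F\cap F'|_j|F+F'|_j$, the concavity of $\beta$ and the strict concavity of $k(N-k)$ give
\[
u_j(F)+u_j(F')\ge2U_j+4N\log P.
\]
So the subspaces with $u_{j-1}(F)<U_{j-1}+2N\log P$ form a chain, and there are at most $N+1$ of them. All other subspaces satisfy $u_j(F)\ge U_{j-1}$ automatically. By (ii), it follows that $U_j\ge U_{j-1}$ with conditional probability $1-O(p_j^{-\kappa_1})$.

Put $\theta=\kappa_1/(2N)$. The conditional expectation of $e^{-\theta(U_j-U_{j-1})}$ is then $O(1)$, so $\E\,e^{-\theta U_J}\ll_\ve s^{\theta\ve/2}$. By Markov's inequality, $U_J\ge-\ve\log s$ with the stated probability. Apply this to the line spanned by a shortest vector.
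\end{proof}

Put $D_{s,y}=\diag\bigl(y^{-n/m}I_m,(y/s)I_n\bigr)$. This matrix is scalar when $y=s^{m/d}$.

\begin{proposition}\label{prop:nondiv}
For every $\ve>0$ there is $\eta>0$ with the following property. Let $s$ be squarefree and $s^\eta$-friable, and let $v\in\Gr_s$ have a diffuse law. Fix $1\le y\le s$ and a proper subspace $\fn\subset\fsl_d(\Q)$. Then each of the following holds with probability $1-O_\ve(s^{-\eta})$:
\begin{enumerate}
\item[(a)] $\hgt(\Lambda_vD_{s,y})\le s^\ve$;
\item[(b)] every nonzero $Y\in\fn$ with $\Lambda_vY\subset\Lambda_v$ has $\|Y\|\ge s^{1/(2d^2)}$.
\end{enumerate}
In particular $\hgt(\Lambda_v)\le s^\ve$ with the same probability.
\end{proposition}

\begin{proof}
Let $\Lambda_j\subset\Z^d$ be the lattice defined by the conditions at $p_1,\dots,p_j$ only. The change of a covolume at step $j$ can be computed over $\Z_p$ with $p=p_j$. There $\Lambda_{j-1}$ becomes $\Z_p^d$, and in suitable coordinates $\Lambda_j$ becomes $\Z_p^m\oplus p\Z_p^n$. For a rational subspace $F$, let $\bar F$ be the reduction modulo $p$ of its set of integer points.

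For (a), take $L_j=\Lambda_jD_{s,y}$, $\beta(k)=\min(k,n)$ and $\rho=1$. The covolume of $F$ is multiplied by $\#(\bar F/(\bar F\cap v_p))$ at step $j$, so (ii) follows from Lemma \ref{lem:generic}(a). If $\dim F=k$, then $|F|_0$ is at least a product of $k$ diagonal entries of $D_{s,y}$. Any such product is monotone in $y$. It is at least $s^{-\min(k,n)}$ at $y=1$, and also at $y=s$ because $n\le m$. This gives (i). The lattice $L_J$ is unimodular, so (a) follows from Lemma \ref{lem:nondiv} and \eqref{eq:reduction} when $\eta$ is small.

For (b) we may assume $\fn\neq0$. Take $L_j=\{Y\in\fn:\Lambda_jY\subset\Lambda_j\}$ with the Hilbert--Schmidt norm, $\beta(k)=\min(k,1)$ and $\rho=s^{1/d^2}$. Condition (i) holds since $|F|_0\ge1$. To check (ii), put $A=\fsl_d(\Z_p)$ and let $B$ be the set of traceless matrices over $\Q_p$ preserving $\Z_p^m\oplus p\Z_p^n$. Then $A\cap B$ is the preimage of $\fp_{v_p}$ in $A$. Also $Y\mapsto pY\bmod p$ maps $B$ to $\fu_{v_p}$ with kernel $A\cap B$. Writing $F$ also for $F\otimes\Q_p$, we obtain
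\[
[F\cap A:F\cap A\cap B]=p^{\dim F-\dim(\bar F\cap\fp_{v_p})},\qquad
[F\cap B:F\cap A\cap B]\le p^{\dim(\bar F\cap\fu_{v_p})}.
\]
Hence $|F|_j\ge p^{e_{v_p}(\bar F)}|F|_{j-1}$. Since $\fn$ is proper, Lemma \ref{lem:generic}(b) gives (ii) for every $F\subset\fn$. Now apply Lemma \ref{lem:nondiv}.
\end{proof}

\section{Escape from subgroups}\label{sec:escape}

Fix a constant $p_0$ which is large in terms of $d$. We call an integer \emph{admissible} if it is squarefree and has no prime factor below $p_0$. A \emph{thin coset modulo $b$} is a set of the form
\[
\prod_{p\mid b}a_pH_p\subset\GL_d(\Z/b\Z),
\]
where $a_p\in\GL_d(\F_p)$ and every $H_p$ is a proper subgroup of $\SL_d(\F_p)$. The class of thin cosets is invariant under left and right translation.

\begin{lemma}\label{lem:nori}
There is $C_0=C_0(d)$ such that, for $p\ge p_0$, a proper subgroup $H<\SL_d(\F_p)$ acting irreducibly on $\fsl_d(\F_p)$ has order at most $C_0$.
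\end{lemma}

\begin{proof}
This is a standard consequence of the work of Nori. Suppose that $p$ divides $\#H$. The logarithms of the elements of order $p$ span a nonzero invariant subspace, so they span $\fsl_d(\F_p)$. The algebraic group generated by the corresponding one-parameter subgroups is then $\SL_d$. By \cite[Theorem B]{Nori}, $H$ contains all $\F_p$-points of order $p$ of this group. So $H=\SL_d(\F_p)$, a contradiction.

Hence $p\nmid\#H$, and $H$ has an abelian normal subgroup $A$ of bounded index \cite[Theorem C]{Nori}. The traceless parts of the elements of $A$ span a commutative invariant subspace, which must be zero. So $A$ consists of scalars, and $\#A\le d$.
\end{proof}

We enlarge $C_0$ so that it also bounds the order of every finite subgroup of $\SL_d(\Q)$. For a matrix $M$ with positive determinant put $\overline M=(\det M)^{-1/d}M$. For each $v\in\Gr_s$ fix an integer matrix $M_v$ with
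\[
\Lambda_v=\Z^dM_v,\qquad\det M_v=s^n,\qquad\hgt(\overline M_v)=\hgt(\Lambda_v).
\]
By \eqref{eq:reduction}, $\|M_v\|\le s^{O(1)}$ for $s\ge2$.

\begin{proposition}\label{prop:escape}
There are $0<c_1\le1$, $C_1\ge1$ and $\eta_1>0$ with the following property. Let $s$ be squarefree and $s^{\eta_1}$-friable, and let $\nu$ be diffuse on $\Gr_s$. Let $b\ge s^{C_1}$ be admissible and coprime to $s$, and let $\cC$ be a thin coset modulo $b$. Then
\[
\nu\{v:M_v\bmod b\in\cC\}\ll s^{-c_1}.
\]
\end{proposition}

\begin{proof}
Call this set $\cZ$. We may assume that $s$ is large and, by \eqref{eq:atom}, that $\#\cZ>C_0$. Let $\Delta\subset\SL_d(\Z[1/s])$ be the group generated by the matrices $M_v^{-1}M_{v'}$ with $v,v'\in\cZ$. Its reduction modulo each $p\mid b$ lies in $H_p$. Let $\cE\subset\End(\fsl_d(\Q))$ be the linear span of $\Ad\Delta$.

\emph{Step 1: $\cE$ is a proper subalgebra.} Suppose not. Then $\End(\fsl_d(\Q))$ has a basis consisting of the images of words of length at most $d^4$ in the generators. The determinant of this basis, relative to an integral basis, is a nonzero element of $\Z[1/s]$ with numerator at most $s^{O(1)}$ in absolute value. Choose $C_0+1$ distinct elements of $\cZ$, and multiply this numerator by one nonzero entry of each of the differences of their matrices $M_v$.

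If $C_1$ is large enough, the result is a nonzero integer of absolute value less than $s^{C_1}$. So it is not divisible by some prime $p\mid b$. For this $p$, the group $H_p$ acts irreducibly on $\fsl_d(\F_p)$ and has more than $C_0$ elements. This contradicts Lemma \ref{lem:nori}.

By Burnside's theorem the operators $\ad Y$ generate $\End(\fsl_d(\Q))$ as an algebra. Therefore
\[
\fn=\{Y\in\fsl_d(\Q):\ad Y\in\cE\}
\]
is a proper subspace.

\emph{Step 2: bounding $\nu(\cZ)$.} Let $\eta>0$ be small in terms of $d$, and take $\eta_1$ much smaller. Factor $s=s's''$ with $s^\eta\le s''\le s^{2\eta}$, and write $v=(v',v'')$ accordingly. By Proposition \ref{prop:nondiv}, the following hold outside a set of mass $O(s^{-c})$, for some $c>0$:
\begin{gather}
\hgt(\Lambda_v)\le s^\eta,\qquad\hgt(\Lambda_{v'})\le s^\eta,\label{eq:good1}\\
\|Y\|\ge s^{1/(4d^2)}\quad\text{whenever }0\ne Y\in\fn\text{ and }\Lambda_{v'}Y\subset\Lambda_{v'}.\label{eq:good2}
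\end{gather}
We claim that each $v'$ has at most $C_0$ extensions $v\in\cZ$ satisfying these conditions. By \eqref{eq:atom} for $s''$, this gives $\nu(\cZ)\ll s^{-c}+s^{-\eta\kappa/2}$, as required.

Suppose that $v_0,\dots,v_{C_0}$ are distinct such extensions. The matrices $N_i=M_{v_i}M_{v'}^{-1}$ are integral, and $\|N_i\|\le s^{4\eta}$ by \eqref{eq:good1}. So the elements
\[
\gamma_i=N_0^{-1}N_i\in M_{v'}\Delta M_{v'}^{-1}
\]
have entries with numerators and denominators of size at most $s^{O(\eta)}$. They are distinct, so they generate an infinite group.

Let $\cE'$ be the algebra generated by the $\Ad\gamma_i$. The set $\{g\in\SL_d(\C):\Ad g\in\cE'\otimes\C\}$ is an infinite algebraic group, so its Lie algebra is nonzero. Hence the linear condition $\ad Y'\in\cE'$ has a nonzero solution $Y'\in\fsl_d(\Q)$. Since $\cE'$ is spanned by words of length at most $d^4$, Cramer's rule gives an integral solution with $\|Y'\|\le s^{O(\eta)}$.

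Put $Y=M_{v'}^{-1}Y'M_{v'}$. Then $0\ne Y\in\fn$, $\Lambda_{v'}Y\subset\Lambda_{v'}$ and $\|Y\|\le s^{O(\eta)}$. For small $\eta$ this contradicts \eqref{eq:good2}.
\end{proof}

The proposition concerns moduli much larger than $s$. The next statement passes to smaller moduli, at the cost of excluding a few primes. Put $\alpha=c_1/(4C_1+4)$.

\begin{corollary}\label{cor:refine}
Let $s$ and $\nu$ be as in Proposition \ref{prop:escape}, with $s$ large. Let $r_1,\dots,r_\ell\le s$ be admissible, pairwise coprime and coprime to $s$. Let $\cY\subset\Gr_s$ satisfy $\nu(\cY)\ge s^{-c_1/2}$. Then there are a subset $\cY'\subset\cY$ of positive mass and a divisor $b<s^{C_1}$ of $r_1\cdots r_\ell$ such that
\begin{equation}\label{eq:nonconc}
\nu\{v\in\cY':M_v\bmod t\in\cC\}\le t^{-\alpha}\nu(\cY')
\end{equation}
for every $i$, every $t\mid r_i$ coprime to $b$, and every thin coset $\cC$ modulo $t$.
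\end{corollary}

\begin{proof}
Start with $\cY'=\cY$ and $b=1$. Whenever \eqref{eq:nonconc} fails, replace $\cY'$ by the set on its left-hand side and $b$ by $bt$. At every stage the matrices $M_v$ with $v\in\cY'$ lie in a single thin coset modulo $b$, and $\nu(\cY')\ge b^{-\alpha}\nu(\cY)$. If $b$ ever reached $s^{C_1}$, then at the first such stage we would have $b\le s^{C_1+1}$ and $\nu(\cY')\ge s^{-3c_1/4}$. This contradicts Proposition \ref{prop:escape}, so the process stops earlier.
\end{proof}

It will be essential that $\alpha$ does not depend on $\ell$ or on the sizes of the $r_i$.

\section{Convolutions modulo squares}\label{sec:conv}

Write $G_t=\SL_d(\Z/t\Z)$. For a probability measure $\sigma$ on a finite group $H$ put
\[
\|\sigma\|_2^2=\sum_{h\in H}\sigma(h)^2,\qquad\cD(\sigma)=\#H\cdot\|\sigma\|_2^2.
\]
Convolving with another probability measure does not increase $\cD$. The aim of this section is the following result.

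\begin{proposition}\label{prop:conv}
For every $\ve>0$ there is $k=k(d,\alpha,\ve)$ with the following property. Let $r$ be admissible and large. Let $\sigma_1,\dots,\sigma_k$ be probability measures on $G_{r^2}$. Suppose that, for all $t\mid r$, the reduction of each $\sigma_j$ modulo $t$ gives mass at most $t^{-\alpha}$ to every thin coset. Then $\cD(\sigma_1*\dots*\sigma_k)\le r^\ve$.
\end{proposition}

We use three known facts.

\begin{enumerate}
\item[(F1)] (\cite[Proposition 8]{SGV}.) For every $\ve>0$ there is $\eta>0$ such that the following holds for all large admissible $r$. Let $\sigma,\sigma'$ be probability measures on $G_r$. If $\|\sigma\|_2>(\#G_r)^{-1/2+\ve}$ and $\sigma(gH)<[G_r:H]^{-\ve}$ for all $g$ and all proper subgroups $H$, then $\|\sigma*\sigma'\|_2<\|\sigma\|_2^{1/2+\eta}\|\sigma'\|_2^{1/2}$.

\item[(F2)] (\cite[Lemma 15]{Var}.) Let $\sigma,\sigma'$ be probability measures on a finite group, and let $B>2$. If $\|\sigma*\sigma'\|_2>B^{-1}\|\sigma\|_2^{1/2}\|\sigma'\|_2^{1/2}$, then there is a symmetric set $\cS$ with
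\[
\#\cS\ll B^{O(1)}\|\sigma\|_2^{-2},\qquad\#\cS^3\ll B^{O(1)}\#\cS,\qquad(\tilde\sigma*\sigma)(\cS)\gg B^{-O(1)}.
\]
Here $\tilde\sigma(g)=\sigma(g^{-1})$, and $\cS^j$ denotes the $j$-fold product set.

\item[(F3)] (\cite[Lemma 2.2]{Hel}.) For symmetric $\cS$ and $j\ge3$ we have $\#\cS^j\le(\#\cS^3/\#\cS)^{j-2}\#\cS$.
\end{enumerate}

Fact (F1) handles the modulus $r$. To pass to $r^2$ we adapt \cite[Section 3]{BV}. Let $\pi:G_{r^2}\to G_r$ be the reduction map.

\begin{lemma}\label{lem:square}
For every $\ve>0$ there is $\eta>0$ such that the following holds for all large admissible $r$. If $\sigma,\sigma'$ are probability measures on $G_{r^2}$ with $\cD(\pi\sigma)\le r^\eta$ and $\cD(\sigma)>r^\ve$, then
\[
\cD(\sigma*\sigma')\le r^{-\eta}\cD(\sigma)^{1/2}\cD(\sigma')^{1/2}.
\]
\end{lemma}

\begin{proof}
Suppose not, and let $\cS$ be given by (F2) with $B=r^{\eta/2}$. We may add the identity to $\cS$. The measure $\pi(\tilde\sigma*\sigma)$ is at most $r^\eta/\#G_r$ at each point. Together with (F3), this gives
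\begin{equation}\label{eq:S}
\#\pi(\cS)\ge r^{-O(\eta)}\#G_r,\qquad\#\cS^j\le r^{O(j\eta)-\ve}\#G_{r^2}\quad(j\ge1).
\end{equation}

\emph{Step 1: a bounded power of $\cS$ surjects modulo a large divisor of $r$.} For $b\mid r$ and $a\in G_b$, let $\rho(b,a)$ be the density in $G_{r/b}$ of the fibre of $\pi(\cS)$ above $a$. Choose $(b,a)$ maximizing $b^{-1/4}\rho(b,a)$. Comparison with $b=1$ gives $b\le r^{O(\eta)}$. Put $r'=r/b$, and let $\lambda$ be the uniform measure on this fibre. By maximality, for each $t\mid r'$ the projection of $\lambda$ to $G_t$ has density at most $t^{1/4}$.

Consider an irreducible representation of $G_{r'}$ which is nontrivial exactly on the factors $G_p$ with $p\mid t$. Its dimension is at least $\prod_{p\mid t}\frac{p-1}2\ge t^{3/4}$. By Plancherel's formula on $G_t$, the measure $\lambda$ acts in it with norm at most $t^{-1/4}$. For $j_0=4d^2+8$, Fourier inversion gives
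\[
\bigl|\#G_{r'}\cdot\lambda^{*j_0}(g)-1\bigr|\le\sum_{t>1}t^{d^2-j_0/4}<1.
\]
So $\cS^{j_0}$ surjects onto $G_{r'}$. Choose a section $\phi:G_{r'}\to\cS^{j_0}$, and put
\[
c(x,y)=\phi(x)\phi(y)\phi(xy)^{-1}\in\cS^{3j_0}.
\]
This element is the identity modulo $r'$.

\emph{Step 2: for each $p\mid r'$ and uniform $x,y$, we have $c(x,y)\not\equiv I_d\bmod p^2$ with probability at least $\frac16$.} Suppose not. Fixing the other components of $x$ and $y$ suitably, we obtain sections $\phi_1,\phi_2,\phi_3:G_p\to G_{p^2}$ such that $\phi_1(x)\phi_2(y)=\phi_3(xy)$ with probability greater than $\frac56$. For each $z\in G_p$ we then have
\[
\phi_1(zx)\phi_1(x)^{-1}=\phi_3(zxy)\phi_3(xy)^{-1}
\]
with probability greater than $\frac23$. Since $x$ and $xy$ are independent, the left-hand side takes one value $\varphi(z)$ for more than $\frac23$ of all $x$. Given $z$ and $z'$, we can choose $x$ which gives the majority value for $z'$ and for $zz'$, and such that $z'x$ gives it for $z$. This shows that $\varphi(zz')=\varphi(z)\varphi(z')$.

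So $\varphi$ splits the map $G_{p^2}\to G_p$. This is impossible. Indeed, the elementary matrix $I_d+E_{12}$ has order $p$ in $G_p$, while for $p\ge5$ the $p$th power of each of its lifts is $I_d+pE_{12}$.

\emph{Step 3: if $0\ne Y\in\fsl_d(\F_p)$, then every element of $\fsl_d(\F_p)$ is a sum of $4d^2$ terms $gYg^{-1}-g'Yg'^{-1}$ with $g,g'\in G_p$.} Since $Y$ is not scalar, there is a nilpotent matrix $E$ of rank one with $EYE\ne0$. Then
\[
E'=(I_d+E)Y(I_d-E)+(I_d-E)Y(I_d+E)-2Y=-2EYE
\]
is nilpotent of rank one, and it is a sum of two such terms. The conjugacy class of $E'$ meets every line of rank one nilpotents, and is stable under multiplication by nonzero squares. Every element of $\F_p$ is a difference of two nonzero squares, and these lines span $\fsl_d(\F_p)$. The claim follows.

\emph{Step 4: conclusion.} Choose $h$ with $2d^2(5/6)^h\le\ve/2$. Take $h$ independent random pairs $(x,y)$, and let $r''$ be the product of those $p\mid r'$ for which at least one of the elements $c(x,y)$ is nontrivial modulo $p^2$. By Step 2, $\E\log(r'/r'')\le(5/6)^h\log r$. Fix pairs for which $\log(r'/r'')$ is at most this bound.

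The kernel of $G_{p^2}\to G_p$ is the additive group $\fsl_d(\F_p)$, on which conjugation acts through $G_p$. By Step 1, conjugating elements in $\cS^{j_0}$ can be prescribed independently at all $p\mid r'$. So by Step 3, the image of $\cS^{O(h)}$ in $G_{(r'')^2}$ contains the kernel of reduction modulo $r''$. By Step 1 again, a further bounded power surjects onto $G_{(r'')^2}$. Thus
\[
\#\cS^{O(h)}\ge(r/r'')^{-2d^2}\#G_{r^2}\ge r^{-\ve/2-O(\eta)}\#G_{r^2}.
\]
For small $\eta$ this contradicts \eqref{eq:S}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conv}]
Let $\eta$ be given by Lemma \ref{lem:square}. Let $H<G_r$ be a proper subgroup, and let $t$ be the product of the primes at which its projection is proper. The groups $G_p$ are quasisimple with distinct simple quotients, so $H$ surjects onto $G_{r/t}$ by Goursat's lemma. Hence $t>1$ and $[G_r:H]<t^{d^2}$, and therefore
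\[
\pi\sigma_j(gH)\le t^{-\alpha}<[G_r:H]^{-\alpha/d^2}.
\]
This bound is inherited by convolutions.

Put $\ve'=\min(\alpha,\eta/2)/d^2$. Let $N_i$ be the supremum of $\|\pi\sigma\|_2$ over all convolutions $\sigma$ of $2^i$ measures satisfying the hypothesis. Taking $H$ trivial gives $N_0\le(\#G_r)^{-\ve'/2}$. By (F1) there is $\eta'>0$ with
\[
N_{i+1}\le\max\bigl((\#G_r)^{-1/2+\ve'},N_i^{1+\eta'}\bigr).
\]
So there is a bounded $i_0$ such that $\cD(\pi\sigma)\le r^\eta$ whenever $i\ge i_0$.

Let $D_i$ be the corresponding supremum of $\cD(\sigma)$. We have $D_{i_0}\le r^{2d^2}$, and Lemma \ref{lem:square} gives $D_{i+1}\le\max(r^\ve,r^{-\eta}D_i)$ for $i\ge i_0$. Hence $D_i\le r^\ve$ for some bounded $i$, and we take $k=2^i$.
\end{proof}

\section{Hecke operators on congruence covers}\label{sec:hecke}

For squarefree $t$, let $X_t$ be the space of pairs $(L,\iota)$, where $L\in X$ and $\iota:L/tL\to(\Z/t\Z)^d$ is an isomorphism. Thus $X_t=\Gamma\bs(G\times\GL_d(\Z/t\Z))$, and $G$ acts on it from the right. Its connected components are the $G$-orbits, and each is isomorphic to $\Gamma(t)\bs G$. We give each component its invariant probability measure. Let $\|\phi\|$ be the maximum over the components of the $L^2$ norm of $\phi$. We call $\phi$ \emph{balanced} if it has mean zero on every component.

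Let $st$ be squarefree. For $x=(L,\iota)\in X_{st}$ and $v\in\Gr_s$, consider the sublattice
\[
\{\xi\in L:\iota(\xi)\bmod p\in v_p\text{ for all }p\mid s\}.
\]
Rescaled, and equipped with the restriction of $\iota$ modulo $t$, it defines a point $x\star v\in X_t$. The map $x\mapsto x\star v$ commutes with the action of $G$. Given a diffuse measure $\nu$ and a weight $w$ on $\Gr_s$, define
\[
(A_s\phi)(x)=\int w(v)\,\phi(x\star v)\,d\nu(v)\qquad(x\in X_{st})
\]
for functions $\phi$ on $X_t$. This operator increases neither the supremum norm nor the Lipschitz constant on components.

Let $T_p$ be the normalized Hecke operator on $X_t$, for $p\nmid t$, which averages over all sublattices $pL\subset L'\subset L$ of index $p^n$. We use the known bound
\begin{equation}\label{eq:gap}
\|T_p\phi\|\ll_dp^{-1/4}\|\phi\|\qquad\text{for balanced }\phi,\text{ uniformly in }t.
\end{equation}
It is obtained as in \cite{COU}. By strong approximation, the balanced functions lie in a part of $L^2(\GL_d(\Q)\R_{>0}\bs\GL_d(\mathbb A))$ with no $\SL_d(\Q_p)$-invariant vector. On that part, \eqref{eq:gap} follows from the local bound of Oh \cite{Oh} for $d\ge3$, and from the bound of Gelbart and Jacquet \cite{GJ} for $d=2$. Neither bound involves $t$.

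\begin{proposition}\label{prop:L2}
For balanced $\phi$ on $X_t$ we have $\|A_s\phi\|\ll s^{-\kappa/3}\|\phi\|$, uniformly in $t$.
\end{proposition}

\begin{proof}
The operator $A_s$ is a composition of operators $A_p$ with $p\mid s$. So it suffices to prove that $A_p\phi$ is balanced and that $\|A_p\phi\|\ll p^{-\kappa/2}\|\phi\|$. The first claim holds because $x\mapsto x\star v$ carries the invariant measure of a component to that of a component.

Fix $x\in X_{pt}$, and let $x'$ be its image in $X_t$ under forgetting the level structure at $p$. Write
\[
\phi(x\star u)=T_p\phi(x')+\Phi(u)\qquad(u\in\Gr_p),
\]
so that $\Phi$ has mean zero for the uniform measure. The points above $x'$ in the component of $x$ are indexed by $h\in G_p$. The value of $A_p\phi$ at such a point is
\[
T_p\phi(x')\int w\,d\nu_p+\int w(v)\Phi(vh)\,d\nu_p(v).
\]
The first term is controlled by \eqref{eq:gap}. The mean square of the second over $h$ is at most
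\begin{equation}\label{eq:var}
\iint\bigl|\E_h\Phi(vh)\overline{\Phi(v'h)}\bigr|\,d\nu_p(v)\,d\nu_p(v').
\end{equation}

Call a pair $(u,u')$ transverse if $u+u'=\F_p^d$. The group $G_p$ is transitive on transverse pairs, and for each $u$ a proportion $1-O(1/p)$ of all $u'$ are transverse to $u$. As $\Phi$ has mean zero, the integrand in \eqref{eq:var} is $O(p^{-1}\E_u|\Phi(u)|^2)$ for transverse $(v,v')$. The other pairs have mass $O(p^{-\kappa})$ by Lemma \ref{lem:generic}(a). So \eqref{eq:var} is $O(p^{-\kappa}\E_u|\phi(x\star u)|^2)$. Integrating over a component completes the proof, since $\kappa\le\frac12$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We prove Theorem \ref{thm:hecke} in Sections \ref{ss:factor}--\ref{ss:cell}, and deduce the other two theorems in Sections \ref{ss:var} and \ref{ss:aa}. For Theorem \ref{thm:hecke} we may assume that $q$ is large, $\int f\,d\mu=0$ and $S(f)\le1$.

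\subsection{Factoring the modulus}\label{ss:factor}
Let $c_1,C_1,\alpha$ be as in Section \ref{sec:escape}. Put $c_2=\kappa/(4d^2)$, and let $k$ be given by Proposition \ref{prop:conv} with $\ve=c_2/4$. Then put
\[
C_2=\frac{32d^2}{c_1},\qquad
\ell=\Bigl\lceil\frac{8d^2C_1C_2^k}{c_2}\Bigr\rceil,\qquad
\theta=\frac1{2(2\ell+C_2^k+1)},\qquad
\zeta=\frac{\min(c_1,\kappa)}{16(2k+6)d^2},
\]
and $Q=q^\theta$. We take $\delta\le\theta\zeta$. Multiplying prime factors of $q$ together greedily, we find pairwise coprime admissible divisors $q_0,r_1,\dots,r_\ell,s_1,\dots,s_k$ of $q$ with
\[
Q^\zeta\le q_0\le Q^{2\zeta},\qquad Q\le r_i\le Q^2,\qquad Q^{2C_2^{k-j}}\le s_j\le Q^{4C_2^{k-j}}.
\]
There are enough primes for this, since the product of these divisors is at most $q^{1/2}$. Put $s_0=q/(q_0s_1\cdots s_k)$, and note that \emph{the $r_i$ divide $s_0$}. Our choices give $\hgt(g_0)\le q_0$ and
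\begin{equation}\label{eq:sizes}
(s_{j+1}\cdots s_k)^{d^2}\le s_j^{c_1/8}\ \ (j\ge1),\qquad
(s_1\cdots s_k)^{C_1/\ell}\le Q^{c_2/(8d^2)},\qquad
q_0^{(2k+6)d^2}\le Q^{\min(c_1,\kappa)/8}.
\end{equation}
All of $s_0,\dots,s_k$ lie between $Q$ and $q$. We take $\delta$ so small that each of them is friable enough for Proposition \ref{prop:escape}, and for Proposition \ref{prop:nondiv} with $\ve=\theta\zeta$. Below, $c$ denotes positive constants which depend only on $d$ and $\kappa$, and not on $\delta$.

\subsection{Reduction to an estimate for one block}
Let $x_0\in X_q$ be the lattice $\Z^dg_0$ with the level structure $\xi g_0\mapsto\xi$. Put $\psi=|A_{q_0}f|$, where $A_{q_0}$ is formed with the given measures and weights at the primes dividing $q_0$. This is a function on $X_{q_0}$ with values in $[0,1]$ and Lipschitz constant at most $1$. By Proposition \ref{prop:L2} we can write
\begin{equation}\label{eq:psi}
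\psi=\psi_0+\psi_1,\qquad\psi_0\text{ balanced},\qquad\psi_1\text{ constant on components},\qquad0\le\psi_1\ll q_0^{-\kappa/3}.
\end{equation}

From now on $v=(v_0,\dots,v_k)\in\Gr_{s_0}\times\dots\times\Gr_{s_k}$ is random, with the law induced by $\nu$. Put $\Psi(v)=\psi(x_0\star v)$. The left-hand side in Theorem \ref{thm:hecke} is at most $\E\Psi$ in absolute value.

Let $E_i$ be the operator which averages over the components of $v$ at the primes dividing $r_i$. We shall prove that
\begin{equation}\label{eq:goal}
\E\min_{1\le i\le\ell}E_i\Psi\ll q^{-c}.
\end{equation}
This suffices. Indeed, $E_i$ is a conditional expectation, so $\E\bigl(\Psi\mathbf 1_{E_i\Psi\le\lambda}\bigr)\le\lambda$ for every $\lambda>0$. Hence
\[
\E\Psi\le\ell\lambda+\lambda^{-1}\E\min_iE_i\Psi,
\]
and we take $\lambda=q^{-c/2}$. The advantage of \eqref{eq:goal} is that the index $i$ may depend on $v$.

\subsection{Decomposition into cells}
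We construct disjoint product sets $\cY_0\times\dots\times\cY_k$, called \emph{cells}, which cover all $v$ outside a set of mass $O(q^{-c})$. On each cell we will have matrices $M_j=M_j(v_j)$ such that $B_j=M_j\cdots M_0$ is a basis matrix of $\Lambda_{(v_0,\dots,v_j)}$, and such that the following hold.
\begin{enumerate}
\item[(C1)] $\cY_0$ is a single point, and $\hgt(\overline M_j)\le q_0$ for all $j$.
\item[(C2)] $M_j$ is constant modulo $q_0s_{j+1}\cdots s_k$, and the entries of $\overline M_j$ vary by at most $q_0^{-2k-4}$.
\item[(C3)] For each $j\ge1$ there is $b_j<s_j^{C_1}$ with the following property. If $t$ divides some $r_i$ and is coprime to $b_j$, then $M_j$ lies in any given thin coset modulo $t$ with conditional probability at most $t^{-\alpha}$.
\end{enumerate}

For $\cY_0$ we take any point $v_0$ with $\hgt(\Lambda_{v_0})\le q_0$, and put $M_0=M_{v_0}$. By Proposition \ref{prop:nondiv}, the omitted points have mass $O(q^{-c})$.

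Suppose that $\cY_0,\dots,\cY_{j-1}$ have been chosen. By (C2), the matrix $B_{j-1}$ is constant modulo $s_j$ on their product, and it is invertible modulo $s_j$. So $v_jB_{j-1}^{-1}\in\Gr_{s_j}$ depends only on $v_j$, and its law is diffuse. Put
\[
M_j=M_{v_jB_{j-1}^{-1}}.
\]
Then $M_jB_{j-1}$ is a basis matrix of $\Lambda_{(v_0,\dots,v_j)}$.

Discard those $v_j$ with $\hgt(\overline M_j)>q_0$, which have mass $O(q^{-c})$. Divide the others into classes on which (C2) holds. By \eqref{eq:sizes}, the number of classes needed is
\[
O\bigl(q_0^{(2k+6)d^2}(s_{j+1}\cdots s_k)^{d^2}\bigr)\le s_j^{c_1/4}.
\]
As long as the unassigned points have mass at least $s_j^{-c_1/4}$, some class contains a set of unassigned points of mass at least $s_j^{-c_1/2}$. Apply Corollary \ref{cor:refine} to this set, which is possible as $r_i\le s_j$. Take the resulting subset as one choice of $\cY_j$, remove it, and repeat. At the end, the points left over have mass less than $s_j^{-c_1/4}$. This completes the construction.

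\subsection{The estimate on a cell}\label{ss:cell}
Fix a cell and condition on it. The matrices $M_1,\dots,M_k$ are now independent. Put $b=b_1\cdots b_k$. Since the $r_i$ are pairwise coprime, \eqref{eq:sizes} gives an index $i$ such that $r=r_i$ satisfies
\begin{equation}\label{eq:gcd}
\gcd(b,r)\le b^{1/\ell}\le r^{c_2/(8d^2)}.
\end{equation}
We shall show that the mean of $E_i\Psi$ over the cell is $O(q^{-c})$. This proves \eqref{eq:goal}.

Fix a point $v^*$ of the cell, and mark the objects attached to it with a star. Put
\[
\Sigma_j=M_j\cdots M_1,\qquad\Sigma=\Sigma_k,\qquad B=B_k=\Sigma M_0,\qquad g=\overline Bg_0,
\]
with $\Sigma_0=I_d$. By (C1) and (C2),
\begin{equation}\label{eq:g}
\hgt(g^*)\le q_0^{k+2},\qquad\|(g^*)^{-1}g-I_d\|\ll q_0^{-1}.
\end{equation}

\emph{The frame is nearly uniform.} Choose $\gamma=\gamma(v)\in\Gamma$ with
\[
\gamma\equiv\Sigma(\Sigma^*)^{-1}\bmod q_0r^2.
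\]
By (C2), $\gamma\in\Gamma(q_0)$. The matrix $\Sigma(\Sigma^*)^{-1}$ is a fixed conjugate of the product, for $j=k,\dots,1$, of the independent matrices $(\Sigma_j^*)^{-1}M_j\Sigma_{j-1}^*$. These have determinant one. By (C3), their laws satisfy the hypothesis of Proposition \ref{prop:conv} for the modulus $r/\gcd(b,r)$. Passing from this modulus to $r$ multiplies $\cD$ by at most $\gcd(b,r)^{2d^2}$. By \eqref{eq:gcd}, the law $\sigma$ of $\gamma$ in $\Gamma(q_0)/\Gamma(q_0r^2)\cong G_{r^2}$ therefore satisfies
\begin{equation}\label{eq:flat}
\cD(\sigma)\le r^{c_2/2}.
\end{equation}

\emph{Removing the conditions at $r$.} Let $\hat v$ be $v$ with its components at the primes dividing $r$ omitted, and put $x(v)=x_0\star\hat v\in X_{q_0r}$. Then
\[
E_i\Psi(v)=(A_r\psi)(x(v)),
\]
where $A_r$ is formed with the weight $1$. Put $z=x(v^*)(g^*)^{-1}$. We claim that
\begin{equation}\label{eq:parent}
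x(v)=z\gamma^{-1}g.
\end{equation}

To see this, put
\[
\tau=(B^*)^{-1}\gamma^{-1}B=(B^*)^{-1}\bigl(\gamma^{-1}\Sigma(\Sigma^*)^{-1}\bigr)B^*\in\SL_d(\Q).
\]
Clearly $\Lambda_{v^*}\tau=\Lambda_v$. For $p\mid q_0$ the matrix $B^*$ lies in $\GL_d(\Z_p)$, and for $p\mid r$ the matrix $p(B^*)^{-1}$ is $p$-integral. The middle factor of $\tau$ is the identity modulo $q_0r^2$. So for every $p\mid q_0r$, the matrix $\tau$ is $p$-integral and congruent to $I_d$ modulo $p$. This is the step which requires the modulus $r^2$.

The completion of $\Lambda_{\hat v}$ at $p$ is $\Z_p^d$ if $p\mid r$, and agrees with that of $\Lambda_v$ otherwise. The same holds for $v^*$. Hence $\tau$ maps $\Lambda_{\hat v^*}$ onto $\Lambda_{\hat v}$, compatibly with reduction modulo $q_0r$. Thus $x(v)=x(v^*)g_0^{-1}\tau g_0$, which is \eqref{eq:parent}. Taking $v=v^*$ in \eqref{eq:parent} also shows that $z$ is fixed by $\Gamma(q_0r^2)$.

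\emph{The second moment.} For $h\in G$ put
\[
\Theta(h)=\frac1{\#G_{r^2}}\sum_{\gamma'\in\Gamma(q_0)/\Gamma(q_0r^2)}\bigl|(A_r\psi_0)(z\gamma'^{-1}h)\bigr|^2.
\]
This is a nonnegative function on $\Gamma(q_0)\bs G$ with Lipschitz constant $O(1)$. Its mean equals the mean of $|A_r\psi_0|^2$ over the component $zG$. By Proposition \ref{prop:L2}, this is $O(r^{-2\kappa/3})$.

The injectivity radius at $g^*$ is $\gg\hgt(g^*)^{-2}$. So for $0<\rho<1$, the ball of radius $\rho$ around $g^*$ in $\Gamma(q_0)\bs G$ has measure $\gg(\rho q_0^{-2k-5})^{d^2}$, by \eqref{eq:g}. Take $\rho=r^{-c_2}$ and average $\Theta$ over this ball. Using \eqref{eq:sizes}, we get
\[
\Theta(g^*)\ll r^{-c_2}+r^{\kappa/4}q_0^{(2k+5)d^2}r^{-2\kappa/3}\ll r^{-c_2}.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:flat}, the mean of $|(A_r\psi_0)(z\gamma^{-1}g^*)|$ over the cell is at most
\[
\bigl(\cD(\sigma)\Theta(g^*)\bigr)^{1/2}\ll r^{-c_2/4}.
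\]
By \eqref{eq:g}, replacing $g^*$ by $g$ changes this mean by $O(q_0^{-1})$. With \eqref{eq:psi} and \eqref{eq:parent}, the mean of $E_i\Psi$ over the cell is therefore
\[
\ll q_0^{-\kappa/3}+r^{-c_2/4}+q_0^{-1}\ll q^{-c}.
\]
This proves \eqref{eq:goal}. Theorem \ref{thm:hecke} follows after decreasing $\delta$ if necessary. \qed

\subsection{Proof of Theorem \ref{thm:friable}}\label{ss:var}
Let $R$ be uniform in $\cR_q(V)$. Its reductions modulo the prime powers exactly dividing $q$ are independent. Let $v_p(R)\in\Gr_p$ be the row space of $(I_m\ R)$ modulo $p$. Its Pl\"ucker coordinates are, up to sign, the constant $1$ and the minors of $R$.

For large $p$, the reduction of $V$ is geometrically irreducible of the same dimension $e$ as the generic fibre, and these functions remain linearly independent on it. By the Lang--Weil estimates \cite{LW}, $\#\cR_p(V)\asymp p^e$, and any hyperplane section contains $O_V(p^{e-1})$ of the points $v_p(R)$. So for a suitable $K=K(V)$ and every $p$ exactly dividing $q$,
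\begin{equation}\label{eq:LW}
v_p(R)\text{ lies in any given hyperplane section with probability at most }K/p.
\end{equation}
Let $\delta_0$ be the exponent in Theorem \ref{thm:hecke} for $\kappa=\frac12$.

We first give an argument which serves for both theorems. Suppose that, for some fixed $\ve_1>0$,
\begin{equation}\label{eq:q1}
q=q_1q',\quad\gcd(q_1,q')=1,\quad q^{\ve_1}\le q_1\le q^\ve,\quad q_1\text{ squarefree and }q_1^{\delta_0}\text{-friable}.
\end{equation}
For $t\mid q$ put $\Lambda(R,t)=\{(\xi,z)\in\Z^m\times\Z^n:\xi R\equiv z\bmod t\}$. Then $x_{q,y}(R)=\Lambda(R,q)D_{q,y}$. Put $y'=yq_1^{-m/d}$. We have $1\le y'\le q'$, and $D_{q,y}$ is a scalar multiple of $D_{q',y'}$. Let
\[
L'=\Lambda(R,q')D_{q',y'},
\]
which is a unimodular lattice depending only on $R\bmod q'$. Suppose that we know, for some $c=c(d,\ve)>0$,
\begin{equation}\label{eq:tight}
\mathbb P\bigl(\hgt(L')>q_1^{\delta_0}\bigr)\ll q^{-c}.
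\end{equation}

Condition on a value of $R\bmod q'$ with $\hgt(L')\le q_1^{\delta_0}$. Choose a basis matrix $B$ of $\Lambda(R,q')$ such that $g_0=BD_{q',y'}$ lies in $G$ and has height $\hgt(L')$. Then $x_{q,y}(R)=[\Lambda_vg_0]$, where $v=(v_p(R)B^{-1})_{p\mid q_1}$ has a diffuse law.

For $\Xi\in\M_{m\times n}(\Z)$ put $\chi_\Xi(R)=e^{2\pi i\langle\Xi,R\rangle/q}$. By the Chinese Remainder Theorem, $\chi_\Xi$ is a weight in the variable $v$. Theorem \ref{thm:hecke} and \eqref{eq:tight} now give, uniformly in $\Xi$,
\[
\E\bigl(\chi_\Xi(R)\,\phi(x_{q,y}(R))\bigr)=\E\chi_\Xi\int_X\phi\,d\mu+O\bigl(S(\phi)q^{-c}\bigr)
\]
for every bounded Lipschitz function $\phi$ on $X$, with a smaller $c$.

If $p$ is large and $p\nmid\Xi$, the linear form $\langle\Xi,R\rangle$ is nonconstant on the reduction of $V$. By Deligne's theorem \cite{Del} and uniform bounds for Betti numbers \cite{Katz}, the corresponding normalized exponential sum over $\cR_p(V)$ is $O_V(p^{-1/2})$. Hence $\E\chi_\Xi\ll\|\Xi\|^{1/2}q_1^{-1/3}$ for $\Xi\ne0$.

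Finally, convolve $f$ in the torus variable with the Fej\'er kernel of degree $H$. This changes $f$ by $O(S(f)H^{-1/2})$. The result is a sum of $O(H^{mn})$ terms $e^{2\pi i\langle\Xi,T\rangle}\phi_\Xi(x)$ with $S(\phi_\Xi)\le S(f)$. Taking $H$ to be a small power of $q$ gives \eqref{eq:main}. Thus \emph{\eqref{eq:q1} and \eqref{eq:tight} imply \eqref{eq:main}}.

Now let $q$ be squarefree and $q^\delta$-friable, with $\delta$ small. Then \eqref{eq:q1} holds with $\ve_1=\ve/2$, and \eqref{eq:tight} follows from Proposition \ref{prop:nondiv}(a) with $s=q'$. This proves Theorem \ref{thm:friable}. \qed

\subsection{Proof of Theorem \ref{thm:almostall}}\label{ss:aa}
Let $\cQ$ be the set of those $q$ which have a factorization \eqref{eq:q1} and whose squarefull part $q_3$ is at most $\log q$. We first show that $\cQ$ has lower density at least $1-\ve$ when $\ve_1$ is small.

Fix an integer $h\ge2/\delta_0$, and an integer $J$ with $2h2^{-J}\le\ve$. Let $q$ be uniform in $[1,x]$. For $J<j\le2J$, let $N_j(q)$ be the number of $h$-element sets of primes in the interval $(x^{2^{-j-1}},x^{2^{-j}}]$ which divide $q$. Put $a=(\log2)^h/h!$. As $x\to\infty$, Mertens' theorem gives
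\[
\E N_j\to a,\qquad\E N_jN_{j'}\to a^2\quad(j\ne j'),\qquad\E N_j^2=O_h(1).
\]
By Chebyshev's inequality, all the $N_j$ vanish with probability $O_h(1/J)+o(1)$. We choose $J$ so that the first term is less than $\ve$.

Almost all $q\le x$ satisfy $q\ge\sqrt x$ and $q_3\le\log q$. If also $N_j(q)>0$, let $q_1$ be the product of $h$ primes in the $j$th interval which divide $q$. Then $q_1$ is $q_1^{2/h}$-friable, and \eqref{eq:q1} holds with $\ve_1=2^{-2J-1}$. This proves the claim about the density.

It remains to check \eqref{eq:tight} for $q\in\cQ$. Write $q'=q_2q_3$, so that $q_2$ is squarefree, and let $0<\rho\le1$. If $\lambda_1(L')<\rho$, there is a nonzero $(\xi,z)\in\Lambda(R,q')$ with
\[
\|\xi\|<\rho\,(y')^{1/m},\qquad|z|<q'/y'.
\]
Here $\xi\ne0$, because $|z|<q'$. By \eqref{eq:LW}, a given such vector lies in $\Lambda(R,q_2)$ with probability at most $K^{\omega(q)}\gcd(\xi,q_2)/q_2$. There are $O(q'/y')$ values of $z$, and the sum of $\gcd(\xi,q_2)$ over the nonzero $\xi$ in question is $O(2^{\omega(q)}\rho^my')$. Hence
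\[
\mathbb P\bigl(\lambda_1(L')<\rho\bigr)\ll(2K)^{\omega(q)}q_3\,\rho^m.
\]
Taking $\rho\asymp q_1^{-\delta_0/d}$ and using \eqref{eq:reduction} gives \eqref{eq:tight}. \qed

\section{An application and a by-product}

\subsection{Application: linear congruences with coefficients on a variety}\label{ss:small}

\begin{corollary}
Let $n=1$ and let $V$ be nondegenerate. There is a set $\cQ_V\subset\Z^+$ of density one such that, as $q\to\infty$ in $\cQ_V$, the lattices $[\Lambda(R,q)]$ with $R\in\cR_q(V)$ equidistribute in $X$.

In particular, let $\Omega\subset\R^d$ be bounded and Jordan measurable, and let $j\ge0$. The proportion of $R\in\cR_q(V)$ for which
\[
R_1\xi_1+\dots+R_m\xi_m\equiv\xi_d\pmod q
\]
has exactly $j$ nonzero solutions in $\Z^d\cap q^{1/d}\Omega$ tends to $\mu\{L:\#((L\setminus\{0\})\cap\Omega)=j\}$.
\end{corollary}

\begin{proof}
For each integer $i\ge d$, let $\cQ_i$ be the set in Theorem \ref{thm:almostall} for $\ve=1/i$, and take $y=q^{m/d}$. Remove finitely many elements from $\cQ_i$, so that the error in \eqref{eq:main} is at most $S(f)/i$ on what remains. The union $\cQ_V$ of these sets has density one, and the error tends to zero along it. This proves the first claim.

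By Siegel's mean value formula, almost every lattice has no nonzero point on $\partial\Omega$. So the set of lattices in the second claim has boundary of measure zero, and that claim follows from the first.
\end{proof}

\subsection{By-product: small orbits of CM points}\label{ss:cm}
Let $d=2$, and fix an imaginary quadratic order $\mathcal O$, viewed as a lattice in $\C=\R^2$. For squarefree $q$ put
\[
C_q=(\mathcal O/q\mathcal O)^\times/(\Z/q\Z)^\times=\prod_{p\mid q}C_p.
\]
For $a\in C_q$, the lattice $\Z a+q\mathcal O$ has complex multiplication by the order $\Z+q\mathcal O$. This defines a homomorphism from $C_q$ to the class group of that order, whose kernel and cokernel are bounded in terms of $\mathcal O$. The discriminant of the order is $\asymp q^2$ in absolute value.

\begin{corollary}
For every $0<\kappa\le\frac12$ there is $\delta>0$ with the following property. Let $q$ be squarefree and $q^\delta$-friable, and let $H=\prod_{p\mid q}H_p$ be a subgroup of $C_q$ with $\#H_p\ge p^\kappa$ for all $p\mid q$. Then for every $a_0\in C_q$ and every bounded Lipschitz function $f$ on $X$,
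\[
\frac1{\#H}\sum_{a\in a_0H}f\bigl([\Z a+q\mathcal O]\bigr)=\int_Xf\,d\mu+O_{\mathcal O,\kappa}\bigl(S(f)\,q^{-\delta}\bigr).
\]
\end{corollary}

\begin{proof}
Distinct elements of $C_p$ span distinct lines in $\mathcal O/p\mathcal O$. So the uniform measure on $a_0H$ gives a diffuse measure on $\Gr_q$. Apply Theorem \ref{thm:hecke} with $\Gamma g_0=[\mathcal O]$ and $w=1$.
\end{proof}

\end{document}
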